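\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\fra}{\mathfrak a}
\newcommand{\frg}{\mathfrak g}
\newcommand{\bm}{\mathbf m}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\,\mathrm d}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Critical trajectories in H\"ormander geometry]{Critical trajectories in H\"ormander geometry\\ and the sharp Harnack inequality}
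\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct critical trajectories for every system of H\"ormander vector fields with drift. No group structure, time variable or controllability is assumed. We deduce the weak and strong Harnack inequalities for the associated equations with bounded measurable coefficients, on the interior of the reachability relation. The constant is $\exp(\frac{A+\eps}{4\lambda}+C\Lambda)$, where $A$ bounds the control cost between the two sets and $\lambda,\Lambda$ are the ellipticity bounds. The weak inequality holds in the endpoint space $L^{Q/(Q-2),\infty}$. Its region of validity is optimal for every system, and the rate $A/4$ is optimal for every evolution system.

This extends the results of Dietert, Mouhot, Niebel and Zacher for the Kolmogorov equation, and sharpens them in that case too. We also answer their question about Moser's logarithmic estimate without a gap in time: it fails in weak $L^1$, and the sharp substitute is weak $L^{1/3}$.
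\end{abstract}
\maketitle

\section{Introduction}

Let $X_0,X_1,\dots,X_d$ be smooth vector fields on an open set $\Omega\subset\R^N$ whose iterated brackets span $\R^N$ at every point. By H\"ormander's theorem \cite{Ho}, the operator $X_0-\sum_{i\ge1}X_i^2$ is hypoelliptic. We study its counterpart with rough coefficients,
\begin{equation}\label{eq:main}
X_0f=(X+b)\cdot(\fra Xf),
\end{equation}
where $X=(X_1,\dots,X_d)$ and $X\cdot F=\sum_{i\ge1}X_iF_i$. The function $b\in L^\infty_\loc(\Omega;\R^d)$ is regarded as part of the system. The choice $b_i=\dv X_i$ gives the divergence form $X_0f+\sum X_i^*(\fra_{ij}X_jf)=0$. The matrix $\fra$ is measurable, not necessarily symmetric, and satisfies
\begin{equation}\label{eq:ell}
\lambda|\xi|^2\le|\xi|_\fra^2:=\langle\fra\xi,\xi\rangle,\qquad|\fra\xi|^2\le\Lambda|\xi|_\fra^2\qquad(\xi\in\R^d).
\end{equation}
Then $\lambda\le\Lambda$ and $\mu:=\Lambda+1/\lambda\ge2$. A function with $f,Xf\in L^2_\loc$ is a weak solution, supersolution or subsolution if \eqref{eq:main} holds in the sense of distributions with $=$, $\ge$ or $\le$ respectively.

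The basic example is the Kolmogorov equation in $\R^{1+2n}$,
\begin{equation}\label{eq:kol}
(\partial_t+v\cdot\nabla_x)f=\nabla_v\cdot(\fra\nabla_vf).
\end{equation}
Dietert, Mouhot, Niebel and Zacher \cite{DMNZ} carried out Moser's method \cite{Mo} for \eqref{eq:kol} and for its higher-order versions with linear drift. Assuming that \eqref{eq:kol} holds in a sufficiently large cylinder, they proved the weak Harnack inequality in $L^p$ for $p<1+\frac1{2n}$, and the Harnack inequality with a constant $C^\mu$. Their tool is a family of \emph{critical trajectories}, obtained by solving a linear control system explicitly. We construct such a family for all H\"ormander systems. We then determine where the Harnack inequality holds and how fast its constant grows as $\lambda\to0$.

\subsection{Critical trajectories}
Give $X_0$ the weight $\nu_0=2$ and $X_1,\dots,X_d$ the weight $\nu_i=1$. The weight $|I|$ of a bracket $X_I$ is the sum of the weights of its entries. We assume that the brackets of weight at most $s$ span $\R^N$ everywhere, for a fixed \emph{step} $s\ge2$. This is no restriction near a compact set. The homogeneous dimension at $z$ is
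\[
Q(z)=\min\big\{|I_1|+\dots+|I_N|:\ |I_l|\le s,\ \det(X_{I_1},\dots,X_{I_N})(z)\neq0\big\}.
\]
It is upper semicontinuous. For \eqref{eq:kol} it equals $4n+2$.

\begin{theorem}\label{thm:traj}
Given $d$ and $s$, there are a closed ball $D\subset\R^L$, for some $L=L(d,s)$, and controls
\[
u_0^\bm(r)=\omega_0^\bm(\log r),\qquad u_i^\bm(r)=r^{-1/2}\omega_i^\bm(\log r)\quad(1\le i\le d),
\]
depending linearly on $\bm\in M:=D\times D$, with the following properties. The functions $\omega_j^\bm$ are bounded and periodic, and $\omega_0^\bm$ is bounded below by a positive constant. For every system of step $s$, every compact $K\subset\Omega$ and every $Q\ge\max_KQ(z)$, there are $\tau_0,C>0$ such that, for $z\in K$ and $0<r\le\tau_0$:
\begin{enumerate}
\item[\textbf{(C1)}] the solution $\gamma=\gamma^\bm(r;z)$ of $\dot\gamma=\sum_{j=0}^du_j^\bm X_j(\gamma)$, $\gamma(0)=z$, satisfies $|\gamma-z|\le C\sqrt r$, and $z\mapsto\gamma$ is injective with Jacobian in $[\frac12,2]$;
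\item[\textbf{(C2)}] $|\{\bm\in M:\gamma^\bm(r;z)\in S\}|\le Cr^{-Q/2}|S|$ for every Borel set $S$;
\item[\textbf{(C3)}] there are vector fields $V_1,\dots,V_d$ on $M$, depending on $r$ and $z$, such that
\[
(D_\bm\gamma)V_i=X_i(\gamma),\qquad\|V_i\|_{C^1(M)}\le Cr^{-1/2}.
\]
\end{enumerate}
\end{theorem}

Property (C3) expresses criticality. An integration by parts in the direction $X_i$ costs $r^{-1/2}$, which is also the size of the forcing.

\subsection{Applications and consequences}
\subsubsection*{The Harnack inequality}
A path $\gamma\colon[0,T]\to\Omega$, $T\ge0$, is \emph{admissible} if it is absolutely continuous and $\dot\gamma=X_0(\gamma)+u\cdot X(\gamma)$ with $u\in L^2(0,T;\R^d)$. The \emph{action} and the \emph{reachability relation} are
\[
\A(z_0,z_1)=\inf\Big\{\int_0^T|u|^2\dx t:\ \gamma\text{ admissible from }z_0\text{ to }z_1\Big\},\qquad\cR=\{\A<\infty\}\subset\Omega\times\Omega.
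\]
We show in Section~\ref{sec:traj} that $\A$ is locally bounded in the interior of $\cR$. The following theorem therefore applies whenever $\overline{U_-}\times\overline{U_+}$ lies in that interior.

\begin{theorem}\label{thm:harnack}
Let $U_\pm\Subset\Omega$ be nonempty open sets, and assume that $\A\le A<\infty$ on a neighbourhood of $\overline{U_-}\times\overline{U_+}$. Let $Q>2$ satisfy $Q\ge Q(z)$ on $\overline{U_-}$, put $\kappa=Q/(Q-2)$, and let $\eps>0$. There are an open set $\Omega'$ with $U_\pm\Subset\Omega'\Subset\Omega$ and a constant $C$, both independent of $\fra,\lambda,\Lambda$, such that every nonnegative weak supersolution of \eqref{eq:main} in $\Omega'$ satisfies
\begin{equation}\label{eq:weak}
\|f\|_{L^{\kappa,\infty}(U_-)}\le\exp\Big(\frac{A+\eps}{4\lambda}+C\Lambda\Big)\inf_{U_+}f.
\end{equation}
If $f$ is a weak solution, the left-hand side may be replaced by $\sup_{U_-}f$.
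\end{theorem}

The theorem covers stationary equations, nonlinear drifts such as $\partial_t+v^2\partial_x$, and fields of varying rank. It also replaces the large cylinder of \cite{DMNZ} by an exact condition. For \eqref{eq:kol} on a product $(0,1)\times\Omega_x\times\Omega_v$ of open convex sets, two distinct points are related by $\cR$ if and only if $t_0<t_1$ and $\frac{x_1-x_0}{t_1-t_0}\in\Omega_v$.

The next result is a converse. We call the system an \emph{evolution system} if there is a smooth function $\mathsf t$ with $X_0\mathsf t=1$ and $X\mathsf t=0$.

\begin{theorem}\label{thm:opt}
Let $U_\pm\Subset\Omega'\Subset\Omega$ be nonempty open sets.
\begin{enumerate}
\item[(a)] Suppose that, for some $\fra$ and $C$, all nonnegative weak supersolutions in $\Omega'$ satisfy $\|f\|_{L^1(U_-)}\le C\inf_{U_+}f$. Then $U_-\times U_+\subset\cR$.
\item[(b)] Suppose that the system is an evolution system and that $A\ge0$. Suppose also that, for $\fra=\lambda\,\mathrm{Id}$ and all small $\lambda$, all positive supersolutions in $\Omega'$ satisfy $\|f\|_{L^1(U_-)}\le Ce^{A/(4\lambda)}\inf_{U_+}f$, with $C$ independent of $\lambda$. Then $\A\le A$ on $U_-\times U_+$.
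\end{enumerate}
\end{theorem}

The other features of \eqref{eq:weak} are already necessary for \eqref{eq:kol}. The solution $e^{-\Lambda t}\cos v_1$ on $\{|v_1|<\pi/2\}$ shows that a term linear in $\Lambda$ is needed, as in \cite{Mo}. Truncations of Kolmogorov's fundamental solution show that $L^{\kappa,\infty}$ cannot be replaced by $L^\kappa$.

\begin{theorem}\label{thm:holder}
Weak solutions of \eqref{eq:main} are locally H\"older continuous with an exponent $\alpha\ge\exp(-C\sqrt{\Lambda/\lambda})$, where $C$ depends only on $d$ and $s$.
\end{theorem}

By an example of Guerra \cite{Gu}, this dependence cannot be improved even for elliptic equations in dimension three or more.

\subsubsection*{The Kolmogorov equation}
For $z_i=(t_i,x_i,v_i)$ and $T=t_1-t_0>0$, the action in the whole space is
\[
\A(z_0,z_1)=\frac{|v_1-v_0|^2}T+\frac{12}{T^3}\Big|x_1-x_0-\frac T2(v_0+v_1)\Big|^2.
\]

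\begin{coro}\label{cor:kol}
For every $\eps>0$, nonnegative weak solutions of \eqref{eq:kol} in $(t_0-T,t_1+T)\times\R^{2n}$ satisfy
\[
f(z_0)\le\exp\Big(\frac{(1+\eps)\A(z_0,z_1)}{4\lambda}+C(n,\eps)\sqrt{\Lambda/\lambda}\Big)f(z_1).
\]
The factor $\frac14$ cannot be lowered.
\end{coro}

The weak $L^1$ estimate for $\log f$ in \cite[Theorem 6.1]{DMNZ} requires a gap in time between the past and the future cylinder. It is asked in \cite[Remark 6.2]{DMNZ} whether the gap can be removed, as in the parabolic case. The answer is no, and we find the exact loss.

\begin{theorem}\label{thm:gap}
Let $K_-=(-1,0)\times B_1\times B_1$ and $K_+=(0,1)\times B_1\times B_1$. For every positive weak supersolution of \eqref{eq:kol} in $(-3,3)\times\R^{2n}$ there is $c\in\R$ such that
\[
|K_-\cap\{\log f-c>y\}|+|K_+\cap\{c-\log f>y\}|\le C(n)\,(\mu/y)^{1/3}\qquad(y>0).
\]
No larger exponent than $\frac13$ is possible, even for global solutions with $\fra=\mathrm{Id}$.
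\end{theorem}

All our estimates are interior estimates for the equation without a source term. We do not determine the best constant in front of $\Lambda$, and for systems that are not evolution systems we do not claim that the rate $A/4$ is optimal.

\subsection{A review of the related literature}
\subsubsection*{Kinetic equations}
H\"older continuity for \eqref{eq:kol} is due to Wang and Zhang \cite{WZ}, and the Harnack inequality to Golse, Imbert, Mouhot and Vasseur \cite{GIMV}. Quantitative proofs were given in \cite{GI,GM}, and higher-order linear drifts are treated in \cite{ADG}. Anceschi, Eleuteri and Polidoro \cite{AEP} stated the inequality for \eqref{eq:kol} on attainable sets, without tracking its constant. Among the works that followed \cite{DMNZ} are Gaussian lower bounds \cite{DN}, transfer of regularity \cite{Ni}, equations with $p$-growth \cite{DNZ} and weighted equations \cite{Ny}. All four concern the Kolmogorov geometry.

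\subsubsection*{General vector fields}
For smooth coefficients, Harnack inequalities go back to Bony \cite{Bo}, and Kogoj and Polidoro \cite{KP} proved one on the interior of the propagation set. For rough coefficients without drift see Lu \cite{Lu}. With a drift, H\"older continuity on homogeneous groups is studied in \cite{WZ,CMS}.

The closest general result is that of Dietert and Hirsch \cite{DH}. For evolution systems they prove local boundedness and a measure-to-pointwise estimate under hypotheses on a smooth comparison problem. They relate these hypotheses to the theorems of H\"ormander and Bony, and announce an application to general systems through the Rothschild--Stein approximation. We know of no earlier Harnack inequality with constant $C^\mu$ for general drifts.

The action appears in the sharp Harnack inequalities of Li and Yau \cite{LY} and, for Kolmogorov operators with constant coefficients, of Pascucci and Polidoro \cite{PP}. Sharp Gaussian rates for rough parabolic operators are due to Norris \cite{No}.

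\subsubsection*{Ideas used here}
The scheme of the proof is that of Moser \cite{Mo} and Bombieri and Giusti \cite{BG}, in the trajectorial form of \cite{NZ,DMNZ}. A dyadic forcing and a two-stage proof of the logarithmic estimate are suggested in \cite[Remarks 2.4 and 6.4]{DMNZ}. Lemma~\ref{lem:lift} is a version of the lifting theorem of Rothschild and Stein \cite{RS}; see also \cite{HM}. Property (C3) is a finite-dimensional analogue of Malliavin's integration by parts.

There are two new ingredients. The first is a self-similar control with two blocks of parameters, used alternately. The second is the observation that the free model does not change when $X$ is multiplied by a constant. This makes the contribution of the two ends of a path to the rate arbitrarily small.

\subsection{Outline of the article}
Section~\ref{sec:traj} constructs the trajectories, and Section~\ref{sec:weak} applies them to weak solutions. Sections~\ref{sec:sob}--\ref{sec:moser} contain the Sobolev inequality, the logarithmic estimate and the Moser iterations. Theorems~\ref{thm:harnack} and \ref{thm:holder} are proved in Section~\ref{sec:proof}, and the kinetic statements in Section~\ref{sec:kol}. The appendix proves Theorem~\ref{thm:opt}.

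\subsection{Notation}
Suprema, infima and oscillations are essential ones, and balls are Euclidean. Constants $C$ never depend on $f,\fra,\lambda,\Lambda$. In Theorem~\ref{thm:traj} and in Sections~\ref{sec:weak}--\ref{sec:moser}, they depend on the system only through $d,s,N$, a bound for $b$, a $C^k$ bound for the fields with $k=k(d,s)$, and a lower bound on $K$ for the largest determinant $|\det(X_{I_1},\dots,X_{I_N})|$ with $|I_l|\le s$ and $\sum|I_l|\le Q$. They are therefore uniform under small $C^k$ perturbations of the fields.

\section{Critical trajectories}\label{sec:traj}

We use Krener's accessibility theorem in the form given by its proof; see \cite{Kr} or \cite[Theorem 8.1]{AS}.

\begin{lemma}\label{lem:krener}
For $z\in\Omega$ and $\eps>0$ there are $W_1,\dots,W_N\in\{X_0,X_0+X_1,\dots,X_0+X_d\}$ and $\bar m\in(0,\eps)^N$ such that the differential of $m\mapsto e^{m_NW_N}\circ\dots\circ e^{m_1W_1}(z)$ at $\bar m$ is invertible.
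\end{lemma}

Apply the inverse function theorem with the starting point as a parameter, both to the system and to its time reversal. For every neighbourhood $\cN$ of $z$ we obtain a neighbourhood $O$ of $z$ and nonempty open sets $O_\pm\subset\cN$ such that
\begin{equation}\label{eq:access}
\A\le1\quad\text{on }(O\times O_+)\cup(O_-\times O).
\end{equation}
If $(z_0,z_1)$ is an interior point of $\cR$, take small neighbourhoods of both points and pick $y_0\in O_+(z_0)$, $y_1\in O_-(z_1)$. Then $\A\le2+\A(y_0,y_1)<\infty$ near $(z_0,z_1)$. Thus $\A$ is locally bounded in the interior of $\cR$.

\subsection{The free model}
Let $\frg$ be the free Lie algebra on $Y_0,\dots,Y_d$ modulo the brackets of weight greater than $s$. Fix a basis $(Y_I)$ of brackets that contains the generators. We identify $\frg$ with $\R^L$ and, by the exponential map, with its simply connected group $G$. An element $Y\in\frg$ is also a left-invariant vector field, with value $Y(\xi)$ at $\xi$ and flow $e^{tY}(\xi)=\xi\cdot(tY)$. The dilations $\delta_\rho Y_I=\rho^{|I|}Y_I$ are automorphisms.

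Let $\pi$ be the linear map with $\pi Y_I=X_I$. Then $[\pi\xi,\pi\zeta]=\pi[\xi,\zeta]$ for homogeneous $\xi,\zeta$ of total weight at most $s$. Put
\[
E_z(\xi)=e^{\pi\xi}(z),\qquad E_{z,\rho}=E_z\circ\delta_\rho.
\]

\begin{lemma}\label{lem:lift}
Let $K$ and $Q$ be as in Theorem~\ref{thm:traj}, and let $R\ge1$, $k\in\mathbb N$. There are $\rho_0,C>0$ such that, for $z\in K$ and $0<\rho\le\rho_0$:
\begin{enumerate}
\item[(i)] $E_{z,\rho}\colon B_R\to\Omega$ is a submersion, injective if $N=L$, whose image lies between $B_{\rho^s/C}(z)$ and $B_{C\rho}(z)$;
\item[(ii)] $|B_R\cap E_{z,\rho}^{-1}(S)|\le C\rho^{-Q}|S|$ for every Borel set $S$;
\item[(iii)] there are smooth vector fields $Z_0,\dots,Z_d$ on $B_R$ with
\[
(DE_{z,\rho})Z_j=\rho^{\nu_j}X_j\circ E_{z,\rho},\qquad\|Z_j-Y_j\|_{C^k(B_R)}\le C\rho.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $DE_z(0)Y_I=X_I(z)$. Choose $N$ basis brackets of total weight at most $Q$ whose determinant at $z$ is largest, and split $\xi=(\xi',\xi'')$ accordingly. On a neighbourhood of $0$ of uniform size, $\xi'\mapsto E_z(\xi',\xi'')$ is injective with Jacobian bounded below. This gives (i). After composition with $\delta_\rho$ the Jacobian is at least $\rho^Q/C$, so (ii) follows from Fubini's theorem.

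For (iii), variation of constants and Taylor's formula give
\[
DE_z(\xi)\zeta=\int_0^1\big((e^{t\pi\xi})_*\pi\zeta\big)(E_z\xi)\dx t=\sum_{l=0}^{s-1}\frac{(-\ad\pi\xi)^l\pi\zeta}{(l+1)!}(E_z\xi)+O(|\xi|^s|\zeta|).
\]
In $G$ we have the classical identity $\sum_l\frac{(-\ad\xi)^l}{(l+1)!}Y_j(\xi)=Y_j$. Use the expansion at the point $\delta_\rho\xi$ with $\zeta=\delta_\rho Y_j(\xi)$. By the identity, the terms of total weight at most $s$ add up to $\rho^{\nu_j}X_j$. All other terms are $O(\rho^{s+1})$. Hence
\[
e_j:=\rho^{\nu_j}X_j\circ E_{z,\rho}-(DE_{z,\rho})Y_j=O(\rho^{s+1}).
\]
Since $e_j$ is smooth in $(\rho,\xi)$ up to $\rho=0$, this estimate holds in $C^k(B_R)$. Let $P(\xi)$ be a smooth right inverse of $DE_z(\xi)$ near $0$, and set $Z_j=Y_j+\delta_{1/\rho}P(\delta_\rho\xi)e_j$. As $\|\delta_{1/\rho}\|\le\rho^{-s}$, this proves (iii).
\end{proof}

\subsection{Construction}
\begin{proof}[Proof of Theorem~\ref{thm:traj}]
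\emph{Step 1: the controls.} Lemma~\ref{lem:krener}, applied in $G$, gives $W_1,\dots,W_L$ in $\{Y_0,Y_0+Y_1,\dots,Y_0+Y_d\}$ and a point $\bar m\in(0,1)^L$ at which
\[
\Psi(m)=(m_1W_1)\cdots(m_LW_L)
\]
has an invertible differential. Choose a closed ball $D\subset(0,1)^L$ centred at $\bar m$ on which $\|D\Psi(\bar m)^{-1}D\Psi-\mathrm{Id}\|\le\frac14$.

Let $\vartheta\in(0,\frac12]$ be fixed below. For $k\ge0$, cut $J_k=(\vartheta^{2k+2},\vartheta^{2k}]$ into $L$ equal intervals. Given $\bm=(m^0,m^1)\in M$, define $u^\bm$ on the $l$-th of them by
\[
\sum_{j=0}^du_j^\bm Y_j=\frac L{|J_k|}\,m_l^{k\bmod2}\,\delta_{\vartheta^k}W_l.
\]
Then $u_0^\bm$ is bounded above and below by positive constants. Writing $\bm^*=(m^1,m^0)$, we have
\begin{equation}\label{eq:selfsim}
\vartheta^{2-\nu_j}u_j^\bm(\vartheta^2r)=u_j^{\bm^*}(r).
\end{equation}
So the controls have the required form, with period $4|\log\vartheta|$.

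\emph{Step 2: the group.} Let $\Gamma^\bm$ be the trajectory of the system $(Y_j)$ that starts at $0$. The map $\bm\mapsto\Gamma^\bm(1)$ is a polynomial whose coefficients are iterated integrals of the controls. The $L^1$ norms of the controls are bounded independently of $\vartheta$, hence so is the $C^1(M)$ norm of this map. By \eqref{eq:selfsim},
\[
\Gamma^{\bm^*}(1)=\delta_\vartheta\big(\Gamma^\bm(1)\big)\cdot\Psi(m^1)=\Psi(m^1)+O(\vartheta)\quad\text{in }C^1(M).
\]
Fix $\vartheta$ so small that $\|D\Psi(\bar m)^{-1}D_{m^1}\Gamma^{\bm^*}(1)-\mathrm{Id}\|\le\frac12$ on $M$. Then $m^1\mapsto\Gamma^{\bm^*}(1)$ is bi-Lipschitz on $D$. For $r\in J_0$ we have
\[
\Gamma^\bm(r)=\delta_\vartheta\big(\Gamma^{\bm^*}(1)\big)\cdot\Pi(r,m^0),
\]
where $\Pi$ is bounded and does not depend on $m^1$. Thus $m^1\mapsto\Gamma^\bm(r)$ is bi-Lipschitz, uniformly in $m^0\in D$ and $r\in J_0$.

\emph{Step 3: a general system.} Property (C1) holds for small $\tau_0$ because $\int_0^r|u^\bm|\le C\sqrt r$. Let $r\in J_k$ and $\rho=\vartheta^k$, so that $\vartheta^2\rho^2<r\le\rho^2$. We suppose that $k$ is even; otherwise exchange the two blocks.

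Apply Lemma~\ref{lem:lift} with three derivatives and with a ball $B_R$ such that $B_{R-1}$ contains all the curves $\Gamma^\bm$. By \eqref{eq:selfsim} and (iii),
\[
\gamma^\bm(r;z)=E_{z,\rho}(\xi(\bm)),
\]
where $\xi(\bm)$ is the position at time $r/\rho^2\in J_0$ of the trajectory of $(Z_j)$ that starts at $0$ with control $u^\bm$. Gr\"onwall's lemma gives $\xi(\bm)=\Gamma^\bm(r/\rho^2)+O(\rho)$ in $C^2(M)$. Since $D$ is convex, $m^1\mapsto\xi(\bm)$ is still uniformly bi-Lipschitz if $\tau_0$ is small. Now (C2) follows from (ii) and Fubini's theorem, and (C3) holds with
\[
V_i=\big(0,\ \rho^{-1}(D_{m^1}\xi)^{-1}Z_i(\xi)\big).\qedhere
\]
\end{proof}

\begin{remark}\label{rem:free}
If $N=L$, the proof shows more. For fixed $r$, one of the two blocks of $\bm$ is mapped diffeomorphically by $\gamma^\bm(r;z)$ when the other is frozen. This map and its inverse are bounded in $C^2$ by a constant depending on $r$.
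\end{remark}

\section{Weak solutions and mollification}\label{sec:weak}

Let $h_\eps$ denote Euclidean mollification. Friedrichs' lemma states that $Wh_\eps-(Wh)_\eps\to0$ in $L^2_\loc$, for every smooth vector field $W$ and every $h\in L^2_\loc$. Suppose that
\begin{equation}\label{eq:ineq}
X_0g\ge X\cdot F+H,\qquad g,Xg,F\in L^2_\loc,\quad H\in L^1_\loc.
\end{equation}
It follows that $Xg_\eps\to Xg$ in $L^2_\loc$, and that, pointwise,
\begin{equation}\label{eq:fried}
X_0g_\eps\ge X\cdot F_\eps+H_\eps+e_\eps,\qquad\text{where }e_\eps\to0\text{ in }L^2_\loc.
\end{equation}

\begin{lemma}\label{lem:chain}
Let $f$ be a weak supersolution with values in a closed interval, on which $\Phi$ is $C^2$ and nondecreasing with $\Phi''$ bounded. Then
\[
X_0\Phi(f)\ge(X+b)\cdot(\fra X\Phi(f))-\Phi''(f)|Xf|_\fra^2.
\]
The inequality is reversed if $f$ is a subsolution instead, or if $\Phi$ is nonincreasing instead.
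\end{lemma}

\begin{proof}
Multiply \eqref{eq:fried}, for $g=f$, $F=\fra Xf$ and $H=b\cdot F$, by $\Phi'(f_\eps)$. Use
\[
\Phi'(f_\eps)\,X\cdot F_\eps=X\cdot(\Phi'(f_\eps)F_\eps)-\Phi''(f_\eps)Xf_\eps\cdot F_\eps.
\]
Along a subsequence, $\Phi'(f_\eps)$ converges in $L^2_\loc$, and $\Phi''(f_\eps)$ converges boundedly almost everywhere. We can therefore pass to the limit. The other cases follow by changing signs.
\end{proof}

When estimating a nonnegative supersolution we add a positive constant to it, and let the constant tend to zero at the end. The lemma then applies to $\log f$ and to $f^p$ for $p<1$.

Fix $0\le\chi_0\in C_c^\infty(\operatorname{int}D)$ with $\int\chi_0^2=1$, and let $\chi(\bm)=\chi_0(m^0)\chi_0(m^1)$. As in \cite{DMNZ}, the mollification along the trajectories is
\[
S_\tau g(z)=\int_Mg(\gamma^\bm(\tau;z))\,\chi^2\dx\bm.
\]

\begin{lemma}\label{lem:rep}
Assume \eqref{eq:ineq}, and let $\tau\le\tau_0$. For almost every $z\in K$, with $\gamma=\gamma^\bm(r;z)$,
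\[
g(z)-S_\tau g(z)\le\int_0^\tau\!\!\int_M\Big[Cr^{-1/2}\chi\,(|Xg|+|F|)(\gamma)-u_0^\bm\chi^2H(\gamma)\Big]\dx\bm\dx r.
\]
\end{lemma}

\begin{proof}
For smooth functions, the left-hand side equals $-\int_0^\tau\int_M\sum_ju_j^\bm(X_jg)(\gamma)\chi^2$. We have $|u_i^\bm|\le Cr^{-1/2}$ for $i\ge1$. In the term $j=0$ we use \eqref{eq:ineq} and $u_0^\bm>0$. By (C3), $(X_iF_i)(\gamma)=V_i(F_i\circ\gamma)$, so
\[
-\int_Mu_0^\bm\chi^2(X_iF_i)(\gamma)\dx\bm=\int_M\dv_\bm(u_0^\bm\chi^2V_i)\,F_i(\gamma)\dx\bm\le Cr^{-1/2}\int_M\chi|F|(\gamma)\dx\bm.
\]
In general, apply this to \eqref{eq:fried}. By (C1), each term of the resulting inequality is continuous from $L^1_\loc$ to $L^1(K)$, so we may let $\eps\to0$.
\end{proof}

\section{The Sobolev inequality}\label{sec:sob}

\begin{prop}\label{prop:sob}
Let $Q>2$, $Q\ge\max_KQ(z)$ and $\kappa=Q/(Q-2)$. If $w,Xw,F,H\in L^2(\Omega)$ and $\pm X_0w\ge X\cdot F+H$ for one choice of sign, then
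\[
\|w_+\|_{L^{2\kappa}(K)}\le C\big(\|w\|_2+\|Xw\|_2+\|F\|_2+\|H\|_2\big).
\]
\end{prop}

\begin{proof}
Replacing $X_0$ by $-X_0$ if necessary, we take the plus sign. Let $T_rh(z)=\int_M|h|(\gamma^\bm(r;z))\dx\bm$. By (C1) and (C2),
\[
\|T_rh\|_{L^p(K)}\le C\|h\|_p,\qquad\|T_rh\|_{L^\infty(K)}\le Cr^{-Q/(2p)}\|h\|_p.
\]
Lemma~\ref{lem:rep} gives $w\le CT_{\tau_0}w+C\,\mathcal I(|Xw|+|F|+|H|)$ on $K$, where $\mathcal Ih=\int_0^{\tau_0}r^{-1/2}T_rh\dx r$. The first term is bounded by $C\|w\|_2$.

For the second term we argue as in \cite{Va}. Let $1\le p<Q$ and $\|h\|_p=1$. The part $r>\tau$ of $\mathcal Ih$ is at most $C\tau^{1/2-Q/(2p)}$. The part $r<\tau$ has $L^p$ norm at most $C\tau^{1/2}$. Choosing $\tau$ so that the first bound equals $y/2$, we get $|\{\mathcal Ih>y\}|\le Cy^{-pQ/(Q-p)}$. By the Marcinkiewicz theorem, $\mathcal I$ maps $L^2$ to $L^{2\kappa}(K)$.
\end{proof}

\section{Estimates for the logarithm of supersolutions}\label{sec:log}

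Let $f$ be a positive supersolution and $g=\log f$. By Lemma~\ref{lem:chain} and \eqref{eq:ell},
\begin{equation}\label{eq:log}
X_0g\ge(X+b)\cdot F+|Xg|_\fra^2,\qquad F=\fra Xg,\qquad|Xg|^2+|F|^2\le\mu|Xg|_\fra^2.
\end{equation}
We first transport smooth averages of $g$ along admissible paths. This is where the sharp constant comes from.

\begin{lemma}\label{lem:transport}
Let $\phi\in C_c^1(\Omega)$ and $u\in L^2(0,T;\R^d)$. Suppose that the flow $(\Theta_t)_{0\le t\le T}$ of $X_0+u(t)\cdot X$ keeps $\supp\phi$ in a compact subset of the domain of $f$. Then, for $0<\eps<1$,
\[
\int(g-g\circ\Theta_T)\,\phi^2\le\frac{\|\phi\|_2^2}{4(1-\eps)\lambda}\int_0^T|u|^2\dx t+\frac{C\Lambda}\eps\|\phi\|_{H^1}^2,
\]
where $C$ depends on the system, the compact set, and bounds for $T$ and $\|u\|_2$.
\end{lemma}

\begin{proof}
Let $\phi_t=(\phi\circ\Theta_t^{-1})|\det D\Theta_t^{-1}|^{1/2}$. Then $\phi_t\in C^1_c$, $\|\phi_t\|_2=\|\phi\|_2$ and $\|\phi_t\|_{H^1}\le C\|\phi\|_{H^1}$. The identity
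\[
\int(g\circ\Theta_T-g)\phi^2=\int_0^T\big\langle X_0g+u\cdot Xg,\ \phi_t^2\big\rangle\dx t
\]
holds for smooth $g$, and by approximation for $g\in L^2_\loc$. Put $h=|\phi_t|\,|Xg|_\fra$. By \eqref{eq:log} and \eqref{eq:ell}, the bracket is at least
\[
\int\Big[h^2-\lambda^{-1/2}|u||\phi_t|h-C\sqrt\Lambda\,(|\phi_t|+|\nabla\phi_t|)h\Big].
\]
Absorb the second term by $(1-\eps)h^2$ and the third by $\eps h^2$.
\end{proof}

Call a smooth system $(Z_j)$ on $B_R\subset G$ \emph{nearly free} if $\|Z_j-Y_j\|_{C^k(B_R)}\le\eta_0$ and $|b|\le1$. Here $R$ and $k$ are large, $\eta_0$ is small, and all three depend only on $d$ and $s$. By our convention on constants, the preceding results hold uniformly for nearly free systems, with $N=L$ and $Q=\sum_I|I|$. Let $\xi_*=\Psi(\bar m)$.

\begin{prop}\label{prop:log}
There are $\varrho,C>0$, depending only on $d$ and $s$, with the following property. For every positive weak supersolution of a nearly free system there is $c\in\R$ such that
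\[
\int_{B_\varrho(0)}(\log f-c)_++\int_{B_\varrho(\xi_*)}(c-\log f)_+\le C\mu.
\]
\end{prop}

\begin{proof}
\emph{Step 1: comparison of averages.} Form the fields $W_l$ of Section~\ref{sec:traj} with $Z_j$ in place of $Y_j$, and let $P(y,m)=e^{m_LW_L}\circ\dots\circ e^{m_1W_1}(y)$. For $Z=Y$ and $y=0$ this is $\Psi(m)$. Choose $\varrho$ and $\eta_0$ so small that, for $y\in B_{2\varrho}(0)$, the map $P(y,\cdot)$ is uniformly bi-Lipschitz on $D$ and its image contains $B_{2\varrho}(\xi_*)$.

Let $\phi_0\in C_c^1(B_{2\varrho}(0))$ and $\phi_1\in C_c^1(B_{2\varrho}(\xi_*))$ have unit $L^2$ norm, and put
\[
\phi^m(y)=\phi_0(y)\,\phi_1(P(y,m))\,|\det D_mP(y,m)|^{1/2}.
\]
The change of variables $m\mapsto P(y,m)$ gives
\[
\int_D\!\int g\,(\phi^m)^2\dx y\dx m=\int g\,\phi_0^2,\qquad\int_D\!\int g(P(y,m))(\phi^m)^2\dx y\dx m=\int g\,\phi_1^2.
\]
The map $P(\cdot,m)$ is the flow of $Z_0+u(t)\cdot Z$ with $|u|\le1$ over a time at most $L$. Apply Lemma~\ref{lem:transport} to $\phi^m$ and integrate in $m$. We obtain
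\begin{equation}\label{eq:avg}
\int g\,\phi_0^2\le\int g\,\phi_1^2+C\mu,
\end{equation}
where $C$ depends on the $C^1$ norms of $\phi_0$ and $\phi_1$.

Let $S^\pm$ be the mollification $S_\tau$ of the system $(\pm Z_0,Z)$. Here $\tau$ is fixed so small that the trajectories move by less than $\varrho$. By Remark~\ref{rem:free}, $S^\pm g(z)$ is an average, over the frozen block, of integrals $\int g\phi^2$ with $\phi\in C_c^1(B_\varrho(z))$, $\|\phi\|_2=1$ and $\|\phi\|_{C^1}\le C$. So \eqref{eq:avg} gives
\begin{equation}\label{eq:c}
c:=\sup_{B_\varrho(0)}S^+g\le\inf_{B_\varrho(\xi_*)}S^-g+C\mu.
\end{equation}

\emph{Step 2: comparison of $g$ with its averages.} Let $h=|Zg|_\fra$. Lemma~\ref{lem:rep} with $H=b\cdot F+h^2$, together with \eqref{eq:log}, yields
\[
(g-S^+g)_+(z)\le C\int_0^\tau\!\!\int_M\Big(C\sqrt\mu\,r^{-1/2}\chi h(\gamma)-\chi^2h(\gamma)^2\Big)_+\dx\bm\dx r.
\]
Integrate over $z\in B_\varrho(0)$. For fixed $r$ and $\bm$, substitute $y=\gamma^\bm(r;z)\in B_{2\varrho}(0)$, using (C1). The number $p=\chi(\bm)h(y)$ no longer depends on $r$, and
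\[
\int_0^\infty(\beta r^{-1/2}p-p^2)_+\dx r\le\beta^2\qquad(\beta,p\ge0).
\]
Hence $\int_{B_\varrho(0)}(g-S^+g)_+\le C\mu$. The same argument for $-g$ and the drift $-Z_0$ gives $\int_{B_\varrho(\xi_*)}(S^-g-g)_+\le C\mu$. Together with \eqref{eq:c}, this proves the proposition.
\end{proof}

\section{Moser iterations}\label{sec:moser}

Let $K,Q,\kappa$ be as in Proposition~\ref{prop:sob}. Let $U\Subset U'\subset K$ be open, and put $\eta=\min\{1,\operatorname{dist}(U,\partial U')\}$. Choose a cutoff $\psi\in C_c^\infty(U';[0,1])$ with $\psi=1$ on $U$ and $|\nabla\psi|\le C/\eta$.

If $w\ge0$ is a weak subsolution or supersolution in $U'$, apply Proposition~\ref{prop:sob} to $\psi^2w$, with flux $\pm\psi^2\fra Xw$. This gives
\begin{equation}\label{eq:locsob}
\|w\|_{L^{2\kappa}(U)}^2\le C\eta^{-2}\int_{U'}\big(w^2+\mu\,\psi^2|Xw|_\fra^2\big).
\end{equation}

Let $f$ be a positive supersolution, $p<1$, $p\ne0$, and $w=f^{p/2}$. By Lemma~\ref{lem:chain}, $w$ is a supersolution if $p>0$ and a subsolution if $p<0$. The same lemma with $\Phi(f)=f^p/p$ gives
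\[
\frac4\beta|Xw|_\fra^2\le\pm\big[X_0(w^2)-2(X+b)\cdot(w\,\fra Xw)\big],\qquad\beta=\frac{|p|}{1-p},
\]
where the sign is that of $p$. Any nonnegative subsolution $w$ satisfies this inequality with the minus sign and $\beta=2$. In both cases we test with $\psi^2$ and use Young's inequality to find
\begin{equation}\label{eq:cacc}
\int\psi^2|Xw|_\fra^2\le C(\beta+\Lambda\beta^2)\eta^{-2}\int_{U'}w^2.
\end{equation}
With \eqref{eq:locsob}, this yields
\begin{equation}\label{eq:RH}
\|w^2\|_{L^\kappa(U)}\le C(1+\mu\beta)^2\eta^{-4}\|w^2\|_{L^1(U')}.
\end{equation}

\begin{prop}\label{prop:mean}
With $C$ depending also on $U$ and $U'$:
\begin{enumerate}
\item[(a)] weak subsolutions in $U'$ satisfy $\sup_Uf_+\le C\mu^C\|f_+\|_{L^1(U')}$;
\item[(b)] nonnegative weak supersolutions in $U'$ satisfy $\|f\|_{L^{\kappa,\infty}(U)}\le C\mu^C\|f\|_{L^1(U')}$.
\end{enumerate}
\end{prop}

\begin{proof}
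(a) For $p\ge2$, approximate $f_+^{p/2}$ from below by $w=\Phi(f)$, where $\Phi\ge0$ is convex and nondecreasing with bounded first and second derivatives. These functions are subsolutions, so \eqref{eq:RH} holds with $f_+^p$ in place of $w^2$ and $\beta=2$. Iteration over $p=2\kappa^j$ gives
\[
\sup_Uf_+\le C\mu^C\eta^{-C}\|f_+\|_{L^2(U')}\le\tfrac12\sup_{U'}f_++C\mu^C\eta^{-C}\|f_+\|_{L^1(U')}.
\]
The supremum on the right is absorbed by the usual iteration over nested sets \cite[Lemma 4.3]{HL}.

(b) Normalise $\|f\|_{L^1(U')}=1$ and choose $U\Subset U''\Subset U'$. Let $p=2/(1+\kappa)<1$, so that $p\kappa=2-p$. By \eqref{eq:cacc} and \eqref{eq:RH}, the integrals of $|Xf^{p/2}|_\fra^2$ and of $f^{2-p}$ over $U''$ are at most $C\mu^C$. The Cauchy--Schwarz inequality then gives $\int_{U''}|Xf|_\fra\le C\mu^C$.

For $y>0$ consider the supersolution $w=\Phi(f)=yf/(y+f)$. We have $w\le f$, $w^2\le yf$, $0\le\Phi'\le1$ and $\Phi'^2\le-y\Phi''$. Testing Lemma~\ref{lem:chain} with the square of a cutoff $\psi$ between $U$ and $U''$, we get
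\[
\int\psi^2|Xw|_\fra^2\le y\int\psi^2|\Phi''(f)||Xf|_\fra^2\le Cy\int_{U''}\big(f+\sqrt\Lambda|Xf|_\fra\big)\le C\mu^Cy.
\]
By \eqref{eq:locsob}, $\|w\|_{L^{2\kappa}(U)}^2\le C\mu^Cy$. Since $w\ge y/2$ on $\{f>y\}$, we conclude that $y\,|U\cap\{f>y\}|^{1/\kappa}\le C\mu^C$.
\end{proof}

\section{The proof of the Harnack inequality}\label{sec:proof}

We need the following case of the Bombieri--Giusti lemma \cite{BG}, \cite[Lemma 2.2.6]{SC}.

\begin{lemma}\label{lem:BG}
Let $(U_\sigma)_{1/2\le\sigma\le1}$ be an increasing family of sets, with $U_1$ a probability space. Let $q_0\in\{1,\infty\}$, $C_1\ge1$ and $0<h\in L^{q_0}(U_1)$. Suppose that $\{\log h>y\}$ has measure at most $C_1/y$ for all $y>0$, and that
\begin{equation}\label{eq:BG}
\|h\|_{L^{q_0}(U_\sigma)}\le\big[C_1(\sigma'-\sigma)^{-C_1}\big]^{1/q}\|h\|_{L^q(U_{\sigma'})}
\end{equation}
for $\frac12\le\sigma<\sigma'\le1$ and $0<q\le\frac12$. Then $\|h\|_{L^{q_0}(U_{1/2})}$ is bounded in terms of $C_1$ only.
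\end{lemma}

\subsection{Nearly free systems}
\begin{prop}\label{prop:model}
There are nonempty open sets $V_\pm\Subset B_R$ and $C_0>1$, depending only on $d$ and $s$, such that nonnegative weak supersolutions of nearly free systems satisfy
\[
\|f\|_{L^1(V_-)}\le C_0^\mu\inf_{V_+}f.
\]
One can arrange that $0\in V_-$, or alternatively that $0\in V_+$.
\end{prop}

\begin{proof}
Take $\varrho$ and $c$ from Proposition~\ref{prop:log}, and let $h=(e^{-c}f)^{1/\mu}$. Let $U_\sigma$, $0<\sigma\le1$, be the ball of radius $\sigma\varrho$ around $0$ or $\xi_*$, with Lebesgue measure normalised on $U_1$. In \eqref{eq:RH} take $p=q/\mu$ with $0\ne q\le\mu/\kappa$. Then $\mu\beta\le C|q|$, so
\[
\|h^q\|_{L^\kappa(U_\sigma)}\le C(1+|q|)^2(\sigma'-\sigma)^{-4}\|h^q\|_{L^1(U_{\sigma'})}.
\]
The constant does not involve $\mu$.

Iterate this with exponents $\pm q_*\kappa^j$, where $0<q_*\le1$, and with gaps $2^{-j-1}(\sigma'-\sigma)$. The product of the constants is at most
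\[
\prod_{j\ge0}\big[C(1+\kappa^j)^22^{4j}(\sigma'-\sigma)^{-4}\big]^{1/(q_*\kappa^j)}\le\big[C(\sigma'-\sigma)^{-C}\big]^{1/q_*}.
\]
With negative exponents, this gives \eqref{eq:BG} for $h^{-1}$ and $q_0=\infty$. With positive exponents, it gives \eqref{eq:BG} for $h$, for any $q_0\in[1,\mu]$ and $0<q\le1$. To see this, choose $q_*\in[q/\kappa,q]$ so that the iteration stops exactly at $q_0$, and use H\"older's inequality to pass from $q_*$ to $q$. In all cases $C_1$ depends only on $d$ and $s$.

By Proposition~\ref{prop:log}, the level-set hypothesis of Lemma~\ref{lem:BG} holds for $h$ on $B_\varrho(0)$ and for $h^{-1}$ on $B_\varrho(\xi_*)$. Hence
\[
\|h\|_{L^1(B_{\varrho/2}(0))}\le C,\qquad\sup_{B_{\varrho/2}(\xi_*)}h^{-1}\le C.
\]
Using \eqref{eq:BG} with $q_0=\mu$ and $q=1$, we improve the first bound to $\|h\|_{L^\mu(B_{\varrho/4}(0))}\le C$. Raising to the power $\mu$ proves the claim with $V_-=B_{\varrho/4}(0)$ and $V_+=B_{\varrho/2}(\xi_*)$.

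Left translations preserve the fields $Y_j$ and Lebesgue measure. After adjusting $R$ and $\eta_0$, we may therefore also use the sets $\xi_*^{-1}\cdot V_\pm$.
\end{proof}

\subsection{General systems}
Let $\theta>0$. Equation \eqref{eq:main} is unchanged if $(X,b,\fra)$ is replaced by $(\theta X,\theta b,\theta^{-2}\fra)$, and the new system has the same $d$ and $s$. Let $E=E_{z,\rho}$ and $(Z_j)$ be given by Lemma~\ref{lem:lift} for the new system.

The pull-back of distributions by a submersion preserves positivity and intertwines related vector fields. So if $f$ is a weak solution or supersolution, then so is $f\circ E$ for the system $(Z_j)$, with coefficients $\rho\theta\,b\circ E$ and $\theta^{-2}\fra\circ E$. This system is nearly free for $\rho\le\rho_0(\theta)$, locally uniformly in $z$. Proposition~\ref{prop:model} gives
\begin{equation}\label{eq:theta}
\|f\circ E\|_{L^1(V_-)}\le C_0^{\theta^2/\lambda+\Lambda/\theta^2}\inf_{V_+}f\circ E
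\end{equation}
for nonnegative supersolutions. The constant $C_0$ does not depend on $\theta$.

\begin{lemma}\label{lem:local}
Let $\cN$ be a neighbourhood of $z\in\Omega$, and let $\eps>0$. There are an open neighbourhood $O$ of $z$, nonempty open sets $O_\pm\subset\cN$ and a constant $C$ such that nonnegative weak supersolutions in $\cN$ satisfy
\[
\|f\|_{L^1(O)}\le Ce^{\eps/\lambda+C\Lambda}\inf_{O_+}f,\qquad\|f\|_{L^1(O_-)}\le Ce^{\eps/\lambda+C\Lambda}\inf_Of.
\]
\end{lemma}

\begin{proof}
Take $\theta^2=\eps/\log C_0$ in \eqref{eq:theta}, and take $\rho$ so small that $E(B_R)\Subset\cN$. As $E$ is a submersion, the sets $E(V_\pm)$ are open and $\inf_{V_+}f\circ E=\inf_{E(V_+)}f$. For the same reason, $\|f\|_{L^1(O')}\le C\|f\circ E\|_{L^1(V_-)}$ whenever $O'\Subset E(V_-)$. The choice $0\in V_-$ gives the first inequality, and the choice $0\in V_+$ gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:harnack}]
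Let $0<\eps<1$. Choose open sets $\cN_\pm$ with $U_\pm\Subset\cN_\pm\Subset\Omega$ such that $\A\le A$ on $\cN_-\times\cN_+$. By Lemma~\ref{lem:local}, we can cover $\overline{U_-}$ by finitely many sets $O^i$ with companions $O^i_+\subset\cN_-$. Likewise we cover $\overline{U_+}$ by finitely many sets $\tilde O^j$ with companions $\tilde O^j_-\subset\cN_+$.

For each pair $(i,j)$, choose an admissible path from a point of $O^i_+$ to a point of $\tilde O^j_-$ with $\int|u|^2\le A+\eps$. Choose $\phi\in C_c^1(O^i_+)$ with $\|\phi\|_2=1$, supported so close to the starting point that the flow keeps $\supp\phi$ inside $\Omega$ and carries it into $\tilde O^j_-$. Let $\Omega'\Subset\Omega$ contain $\cN_\pm$ and these finitely many compact tubes. Lemma~\ref{lem:transport} and Jensen's inequality give
\[
\log\inf_{O^i_+}f\le\int\phi^2\log f\le\log\big(C\|f\|_{L^1(\tilde O^j_-)}\big)+\frac{A+\eps}{4(1-\eps)\lambda}+C\Lambda.
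\]
We combine this with Lemma~\ref{lem:local} at both ends, sum over $i$ and minimise over $j$:
\[
\|f\|_{L^1(\bigcup O^i)}\le C\exp\Big(\frac{A+\eps}{4(1-\eps)\lambda}+\frac{2\eps}\lambda+C\Lambda\Big)\inf_{U_+}f.
\]

By upper semicontinuity, $Q(z)\le Q$ near $\overline{U_-}$. Proposition~\ref{prop:mean} therefore replaces the left-hand side by $\|f\|_{L^{\kappa,\infty}(U_-)}$, or by $\sup_{U_-}f$ for solutions, at the price of a factor $C\mu^C$. This factor is at most $e^{\eps/\lambda+C'\Lambda}$, because $\log\mu=o(\mu)$ and $1\le\sqrt{\Lambda/\lambda}\le\eps'/\lambda+\Lambda/\eps'$ for every $\eps'>0$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Solutions are locally bounded by Proposition~\ref{prop:mean}(a). Take $\theta^2=\sqrt{\lambda\Lambda}$, so that the exponent in \eqref{eq:theta} is $\mu_*=2\sqrt{\Lambda/\lambda}$. Use the version with $0\in V_+$, and fix $\sigma=\sigma(d,s)<1$ with $\delta_\sigma B_R\subset V_+$.

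Let $\omega(\rho)$ be the oscillation of $f$ on $E_{z,\rho}(B_R)$. Apply \eqref{eq:theta} to $\sup f-f$ and to $f-\inf f$, with the extrema taken over that set, and add the two inequalities:
\[
|V_-|\,\omega(\rho)\le C_0^{\mu_*}\big(\omega(\rho)-\omega(\sigma\rho)\big).
\]
Hence $\omega(\rho)=O(\rho^{\alpha_0})$, locally uniformly in $z$, with $\alpha_0\ge C(d,s)^{-\mu_*}$. By Lemma~\ref{lem:lift}(i), $f$ is H\"older continuous with exponent $\alpha_0/s$.
\end{proof}

\section{The Kolmogorov equation}\label{sec:kol}

For $\xi,\zeta\in\R^n$, direct differentiation shows that
\begin{equation}\label{eq:exp}
f(t,x,v)=\exp\Big(\frac1\lambda\Big[\xi\cdot x+(\zeta-t\xi)\cdot v+\int_0^t|\zeta-t'\xi|^2\dx t'\Big]\Big)
\end{equation}
solves \eqref{eq:kol} with $\fra=\lambda\,\mathrm{Id}$.

\begin{proof}[Proof of Corollary~\ref{cor:kol}]
By Galilean invariance we may assume $z_0=0$. Write $\A=\A(0,z_1)$ and $\theta^2=\A+\sqrt{\lambda\Lambda}$. The function $f(Tt,\theta T^{3/2}x,\theta T^{1/2}v)$ solves \eqref{eq:kol} in $(-1,2)\times\R^{2n}$ with ellipticity bounds $\lambda/\theta^2$ and $\Lambda/\theta^2$. The rescaled endpoint has action $\A/\theta^2$, so it lies in the compact set $\{t=1,\ \A(0,\cdot)\le1\}$.

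The action is continuous, so finitely many applications of Theorem~\ref{thm:harnack} cover this set. They give
\[
\log\frac{f(0)}{f(z_1)}\le\frac{\A+\eps\theta^2}{4\lambda}+\frac{C\Lambda}{\theta^2}\le\frac{(1+\eps)\A}{4\lambda}+\Big(\frac\eps4+C\Big)\sqrt{\Lambda/\lambda}.
\]

For the sharpness, note that the optimal control from $z_0$ to $z_1$ is affine in $t$. Write it as $u=-2(\zeta-t\xi)$. Along the optimal path, the solution \eqref{eq:exp} satisfies $\frac{\mathrm d}{\mathrm dt}\log f=-|u|^2/(4\lambda)$. Thus $f(z_0)=e^{\A/(4\lambda)}f(z_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For $0<h<1$ put
\[
a_-(h)=\log\|f\|_{L^1(K_-\cap\{t<-h\})},\qquad a_+(h)=\log\inf_{K_+\cap\{t>h\}}f.
\]
We claim that $a_-(h)\le a_+(h)+C_1\mu h^{-3}$, with $C_1=C_1(n)$.

Let $I_-\subset(-1,-h)$ and $I_+\subset(h,1)$ be intervals of length at most $h$. Let $\ell\in[2h,2]$ be their distance, and let $t_*$ be the right endpoint of $I_-$. The function $f(t_*+\ell t,x,v/\ell)$ is a supersolution in $(-1,2)\times\R^{2n}$ with ellipticity bounds $\ell^3\lambda$ and $\ell^3\Lambda$. Apply Theorem~\ref{thm:harnack} with $U_-=(-\frac12,0)\times B_1\times B_2$ and $U_+=(1,\frac32)\times B_1\times B_2$. We obtain
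\[
\|f\|_{L^1(I_-\times B_1\times B_1)}\le e^{C\mu h^{-3}}\inf_{I_+\times B_1\times B_1}f,
\]
where the Jacobian has been absorbed in the exponential. Summing over at most $2/h$ intervals $I_-$ and minimising over $I_+$ proves the claim.

The function $a_-$ is nonincreasing and $a_+$ is nondecreasing. Applying the claim at $\min\{h,h'\}$ gives $a_-(h)-C_1\mu h^{-3}\le a_+(h')+C_1\mu h'^{-3}$ for all $h,h'$. So there is $c\in\R$ such that
\[
a_-(h)\le c+C_1\mu h^{-3},\qquad a_+(h)\ge c-C_1\mu h^{-3}\qquad(0<h<1).
\]
Given $y>0$, take $h=(2C_1\mu/y)^{1/3}$; if $h\ge1$ there is nothing to prove. The level set in $K_+$ lies in $\{t\le h\}$ up to a null set. By Chebyshev's inequality, the part of the level set in $K_-$ with $t<-h$ has measure at most $e^{-y/2}\le Ch$. This proves the estimate.

For the sharpness, take $\lambda=1$, $\zeta=0$ and $\xi=ke_1$ in \eqref{eq:exp}, so that
\[
\log f=k(x_1-tv_1)+k^2t^3/3.
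\]
For large $k$ we have $|\log f-kx_1|<k/4$ when $|t|<\frac12k^{-1/3}$ and $|v|<1$. Restrict to these times. If $c\le0$, then $\log f-c>k/4$ on the part of $K_-$ where $x_1>\frac12$. If $c\ge0$, then $c-\log f>k/4$ on the part of $K_+$ where $x_1<-\frac12$. Whatever $c$ is, one of the two level sets at height $y=k/4$ has measure at least $k^{-1/3}/C$.
\end{proof}

\appendix
\section{Optimality of the region and of the rate}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
(a) Let $(z_0,z_1)\in U_-\times U_+$. By \eqref{eq:access}, there is a nonempty open set $O_0\subset U_-$ whose points can be reached from $z_0$. There is also a nonempty open set $O_1\subset U_+$ from whose points $z_1$ can be reached.

The set $S$ of points that can be reached from $O_0$ is open. Its indicator function $f$ is nondecreasing along the flow of $X_0+u\cdot X$, for every constant $u\in\R^d$. Hence $X_0f+u\cdot Xf\ge0$ as a distribution for all $u$, which forces $Xf=0$ and $X_0f\ge0$. So $f$ is a weak supersolution, whatever $\fra$ is. The hypothesis gives $f=1$ almost everywhere in $U_+$. Therefore $S$ meets $O_1$, and $(z_0,z_1)\in\cR$.

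(b) We use the classical exponential ansatz from the theory of large deviations. Suppose that $\A(z_0,z_1)>A$ for some $(z_0,z_1)\in U_-\times U_+$, and choose an open set $\Omega''$ with $\Omega'\Subset\Omega''\Subset\Omega$. For $k\in\mathbb N$ and $z\in\Omega''$ let
\[
\psi_k(z)=\inf\Big\{k|\gamma(0)-z_0|+\int_0^T\Big(\frac{|u|^2}4+k|e|\Big)\dx t\Big\}.
\]
The infimum is over $T\ge0$ and paths in $\Omega''$ with $\gamma(T)=z$ and $\dot\gamma=X_0+u\cdot X+e$, where $e\in L^1(0,T;\R^N)$.

We have $\psi_k(z_0)=0$. Appending a segment run at very high speed shows that $\psi_k$ is locally $k$-Lipschitz. Appending a piece with $e=0$ and constant $u$ gives $X_0\psi_k+u\cdot X\psi_k\le|u|^2/4$ at every point of differentiability. The choice $u=2X\psi_k$ yields
\begin{equation}\label{eq:HJ}
X_0\psi_k+|X\psi_k|^2\le0\quad\text{almost everywhere}.
\end{equation}

We claim that $\psi_k(z_1)>A/4$ for some $k$. Otherwise there are paths $\gamma_k$ ending at $z_1$ with $\gamma_k(0)\to z_0$, $\|e_k\|_1\to0$ and $\limsup\|u_k\|_2^2\le A$. Their durations converge, because
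\[
T_k=\mathsf t(z_1)-\mathsf t(\gamma_k(0))+O(\|e_k\|_1).
\]
The paths are equicontinuous. Along a subsequence they converge uniformly, and the controls $u_k$ converge weakly in $L^2$. The limit is an admissible path in $\overline{\Omega''}$ from $z_0$ to $z_1$ with $\int|u|^2\le A$. This is a contradiction.

Fix such a $k$, and let $\eta>0$. The left-hand side of \eqref{eq:HJ} is convex in $\nabla\psi_k$ and has continuous coefficients. A sufficiently fine mollification $\tilde\psi$ of $\psi_k$ therefore satisfies $X_0\tilde\psi+|X\tilde\psi|^2\le\eta$ on $\Omega'$. For small $\eta$, the function $\psi=\tilde\psi-2\eta\mathsf t$ satisfies
\[
X_0\psi+|X\psi|^2\le-\eta\ \text{ in }\Omega',\qquad\psi(z_1)-\psi(z_0)>A/4.
\]
For $f=e^{-\psi/\lambda}$ and small $\lambda$ we then have
\[
X_0f-\lambda(X+b)\cdot Xf=\frac f\lambda\big(-X_0\psi-|X\psi|^2+\lambda(X+b)\cdot X\psi\big)\ge0\quad\text{in }\Omega'.
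\]
Since $\psi$ is continuous,
\[
\liminf_{\lambda\to0}\lambda\log\frac{\|f\|_{L^1(U_-)}}{\inf_{U_+}f}\ge\psi(z_1)-\psi(z_0)>\frac A4.
\]
This contradicts the hypothesis.
\end{proof}

\end{document}
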